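# Finite-time blow-up for the cubic hyperbolic nonlinear Schrödinger equation on $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Schwartz solutions of $iu_t+u_{x_1x_1}+u_{x_2x_2}-u_{zz}+|u|^2u=0$ that blow up in finite time at a single point. Thus normal dispersion does not always arrest collapse. Every rate $\|u(t)\|_{L^\infty}\asymp(T-t)^{-(1+\alpha)/2}$ with small $\alpha>0$ occurs. We first construct a collapsing filament that solves the equation to infinite order. We then remove the error by placing small waves with nearly null frequencies in the initial data.

## 1. Introduction

Write $X=(x,z)\in\mathbb R^2\times\mathbb R$ and $\Box=\Delta_x-\partial_z^2$. We study
$$\mathrm{NLS}(u):=i\partial_tu+\Box u+|u|^2u=0. \tag{1}$$
This is the standard model for a light pulse in a self-focusing medium with normal dispersion.

Shen and Wang [1] used exact solutions along null directions to prove norm inflation for the cubic hyperbolic NLS on $\mathbb T^2$ and $\mathbb T^3$. Those solutions become large but stay smooth for all time. We address the stronger question of whether a smooth, localized solution can become singular.

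### Previous results

Equation (1) has the same Strichartz estimates as the elliptic equation (Ghidaglia–Saut [2]). It is therefore locally well-posed in $H^s$ for $s\ge\frac12$, and small $H^{1/2}$ data give global solutions. It has no localized travelling waves [3]. For the periodic theory see [4, 5].

Two kinds of singular solutions were known.

- Some non-decaying solutions blow up. Examples are the $z$-independent solutions and those of Correia–Figueira [6].
- Dispersive blow-up [7] is a linear focusing effect. It needs data of limited Sobolev regularity, and the solution continues in its Sobolev class.

The energy of (1) is indefinite, and the usual virial proof of blow-up does not apply. Formal and numerical work indicates that normal dispersion splits a pulse and arrests its collapse [8, 9, 10]. Whether it always does so is a long-standing question; see [11, 12, 13]. To my knowledge, neither global regularity nor blow-up was known for large Schwartz data.

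### New results

Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$. For $\alpha>0$ put
$$\gamma=\tfrac12(1+\alpha),\qquad \delta=\tfrac12(1-3\alpha).$$

**Theorem 1.** *For every sufficiently small $\alpha>0$ there are $T>0$ and a solution $u\in C^\infty([0,T);\mathcal S(\mathbb R^3))$ of (1) with the following properties as $\tau=T-t\to0$.*

1. *$\|u(t)\|_{L^\infty}\asymp\tau^{-\gamma}$ and $\|u(t)\|_{L^3}^3\gtrsim\tau^{-2\alpha}$. In particular $\|u(t)\|_{H^s}\to\infty$ for all $s\ge\frac12$.*
2. *$u$ extends smoothly to $([0,T]\times\mathbb R^3)\setminus\{(T,0)\}$.*
3. *For a smooth positive even function $L$, locally uniformly in $(y,\eta)$,*
$$\tau^\gamma|u(t,\tau^\gamma y,\tau^\delta\eta)|\to L(\eta)^{-1}Q\big(y/L(\eta)\big).$$

The scaling $u\mapsto Ru(R^2t,RX)$ gives the following strong form of norm inflation. Its range is sharp by the small-data theory.

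**Corollary 2.** *For every $s<\frac12$ and $\varepsilon>0$ there is $u_0\in\mathcal S(\mathbb R^3)$ with $\|u_0\|_{H^s}<\varepsilon$ whose solution blows up before time $\varepsilon$.*

Equation (1) is invariant under $u(t)\mapsto\bar u(T-t)$. From now on we work with $t>0$ and put the singularity at $t=0$. A smooth function is *flat* if each of its derivatives is $O(t^n)$ for every $n$, uniformly in $X$. We write $\partial^k$ for any space-time derivative of order $k$, and $B_r=\{|X|\le r\}$.

The main tool is a general statement that needs no spectral or stability hypothesis.

**Theorem 3.** *Let $U\in C^\infty((0,t_0]\times\mathbb R^3)$ be supported in $|X|\le1$. Assume*
$$|\partial^kU|\lesssim_k t^{-1-2k}\quad(k\ge0),\qquad \mathrm{NLS}(U)\text{ is flat}. \tag{2}$$
*Then for some $T>0$ there is an exact solution $u$ of (1) on $(0,T]$ such that $u-U\in C^\infty([0,T];\mathcal S(\mathbb R^3))$ and $u-U$ is flat on $B_1$.*

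### Method

Sections 2 and 3 construct a singular $U$ satisfying (2). On each plane $z=\text{const}$ it is close to a rescaled copy of $Q$. Its phase obeys the modulation equation derived formally by Fibich, Malkin and Papanicolaou [9]; see also [8]. We prove that this equation has singular self-similar solutions and correct them to all orders.

Sections 4 and 5 prove Theorem 3. A flat error is not automatically harmless, because an energy estimate loses a factor $\exp(C\int\|U\|_\infty^2\,dt)$, which grows faster than any power of $1/t$.

We use the null cone instead. Two fast waves with almost opposite, almost null frequencies have a slowly varying product. Through the term $\bar Uw^2$, a sum $w$ of such pairs exerts a prescribed low-frequency force. We choose this force to cancel the low-frequency part of the linearized potential. Local smoothing handles the high-frequency part.

Producing low frequencies from fast oscillations is familiar from control theory [14] and convex integration [15]. Solving from the singular time with a flat remainder follows Bourgain–Wang [16].

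The data we obtain are special, and we claim no stability. The cubic problems on $\mathbb R^2$ and $\mathbb T^2$, and (1) with the opposite sign of the nonlinearity, are not settled here.

## 2. The modulation equation

Let $\Omega=\{(t,z):t\ge0\}\setminus\{(0,0)\}$. Let $\mathcal H^d$ be the space of real functions that are smooth on $\Omega$ up to the boundary, even in $z$, and homogeneous:
$$f(rt,r^\delta z)=r^df(t,z)\qquad(r>0).$$
For a constant $c>0$ define
$$\mathcal E(\zeta)=-\partial_t(\lambda^3\lambda_{tt})-c\,\zeta_{zz},\qquad\lambda=\zeta_t^{-1/2}.$$

**Proposition 4.** *Let $\alpha>0$ be small and $c>0$.*

*(a) There is $\zeta_0\in\mathcal H^{-\alpha}$ with $\partial_t\zeta_0>0$ on $\Omega$ and $\mathcal E(\zeta_0)=0$.*

*(b) The linearization $\mathcal E'(\zeta_0):\mathcal H^d\to\mathcal H^{d-2\delta}$ is onto for every real $d$.*

Both parts reduce to ODEs with an irregular singular point on the axis $z=0$. We treat that point first. Let $D=\eta\partial_\eta$.

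**Lemma 5.** *Let $\Psi_1,\Psi_2$ be smooth functions of $(\eta,\varphi,D\varphi,D^2\varphi,D^3\varphi)$ near the origin, even in $\eta$, with $\Psi_2(0)>0$. For small $\eta_0>0$, the equation*
$$\varphi''=\Psi_1+\Psi_2D^4\varphi \tag{3}$$
*has a smooth even solution on $[-\eta_0,\eta_0]$ with $\varphi(0)=0$.*

*Suppose also that the $\Psi_i$ depend smoothly on a parameter $\alpha$, and that $\eta^2/2$ is a solution for $\alpha=0$. Then $\eta_0$ can be taken independent of small $\alpha$, and the 3-jet of $\varphi$ at $\eta_0$ tends to that of $\eta^2/2$ as $\alpha\to0$.*

*Proof.* Put $r=1/\eta$ and take $g(r)=\varphi''(\eta)$ as the unknown, so that $\varphi(\eta)=\int_0^\eta(\eta-s)g(1/s)\,ds$. Then $|\varphi|,|D\varphi|\le\eta^2\sup_{r'\ge r}|g(r')|$, and
$$D^2\varphi=D\varphi+\eta^2g,\qquad D^3\varphi=D^2\varphi+2\eta^2g-\eta g',$$
$$D^4\varphi=D^3\varphi+4\eta^2g-3\eta g'+g''.$$
With $A=\Psi_2(0)$, equation (3) becomes
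$$g-Ag''=\Psi_1(0)+R[g].$$
On bounded subsets of $C_b^2([r_0,\infty))$, with $r_0$ large, we have $|R[g](r)|\lesssim r^{-1}$ and
$$|R[g]-R[\tilde g]|(r)\lesssim r^{-1}\sup_{r'\ge r}\sum_{i\le2}|(g-\tilde g)^{(i)}(r')|. \tag{4}$$

The operator $1-A\partial_r^2$ with the Neumann condition at $r_0$ has an inverse $C_b\to C_b^2$. It is given by even reflection and convolution with $e^{-|r|/\sqrt A}/(2\sqrt A)$, so its norm is independent of $r_0$. For large $r_0$, the contraction principle gives a solution in the unit ball around the constant $\Psi_1(0)$. This solution depends continuously on parameters. If $\eta^2/2$ solves (3), the fixed point is $g=1$.

It remains to prove smoothness at $\eta=0$. Equation (3) has an even formal solution $\sum_{k\ge1}\varphi_k\eta^{2k}$, because the coefficient of $\eta^{2k}$ on the right involves only $\varphi_1,\dots,\varphi_k$. Let $\tilde\varphi$ be smooth and even with this Taylor series, and let $\tilde g(r)=\tilde\varphi''(1/r)$. For large $r$, the difference $e=g-\tilde g$ satisfies
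$$e-Ae''=R[g]-R[\tilde g]+O(r^{-\infty}).$$
A bounded solution of $e-Ae''=O(r^{-n})$ is $O(r^{-n})$ together with its first two derivatives. By (4) and induction, $\varphi-\tilde\varphi=O(\eta^\infty)$.

Solving (3) for $D^4\varphi$ and differentiating shows that each derivative of $\varphi$ grows at most like a power of $1/\eta$. By interpolation on $[\eta/2,\eta]$, all derivatives of $\varphi-\tilde\varphi$ are $O(\eta^\infty)$. Hence the even extension of $\varphi$ is smooth. ∎

*Proof of Proposition 4(a).* Rescaling $z$, we may take $c=\alpha/4$. We first find a positive $\omega=\lambda^{-2}\in\mathcal H^{-1-\alpha}$ with
$$-\partial_t^2(\lambda^3\lambda_{tt})=\tfrac\alpha4\,\omega_{zz}. \tag{5}$$
Write $\omega=t^{-1-\alpha}\Theta(\xi)$, with $\xi=zt^{-\delta}$ and $D=\xi\partial_\xi$. Then (5) reads
$$(2\alpha-\delta D)(2\alpha-1-\delta D)B=\tfrac\alpha4\Theta'', \tag{6}$$
where
$$B=-\Theta^{-3/2}(\gamma-\delta D)(\gamma-1-\delta D)\Theta^{-1/2}.$$
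For $\alpha=0$ a solution is $\omega=(t+z^2)^{-1}$, that is, $\Theta_0=(1+\xi^2)^{-1}$ and $B=\frac14$. We perturb it in three regions.

*Inner region.* Put $\xi=\sqrt\alpha\,\eta$ and $\Theta=1-2\alpha\varphi(\eta)$. Then $B=\gamma(1-\gamma)+\alpha\tilde B$, where $\tilde B$ is a smooth function of $(\alpha,\varphi,D\varphi,D^2\varphi)$. At $\alpha=0$ it equals $\frac14(4-D^2)\varphi$. Equation (6) becomes
$$\varphi''=4(1-2\alpha)\gamma(1-\gamma)-2(2\alpha-\delta D)(2\alpha-1-\delta D)\tilde B.$$
This has the form (3). At $\alpha=0$ it is
$$\varphi''=1+\tfrac18D(D-2)(D+2)^2\varphi,$$
which $\eta^2/2$ solves. Lemma 5 gives a smooth even solution on $|\xi|\le\xi_\alpha:=\sqrt\alpha\,\eta_0$.

*The region $\xi_\alpha\le\xi\le1$.* Let $Y=(\Theta-1,D\Theta,D^2\Theta,D^3\Theta)$. Let $Y_0=O(\xi^2)$ be the same vector for $\Theta_0$, and put $Z=Y-Y_0$. By Lemma 5, $Z(\xi_\alpha)=o(\xi_\alpha^2)$ as $\alpha\to0$.

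The coefficient of $D^4\Theta$ in (6) is $\delta^4/(2\Theta^3)$, and $\Theta''=\xi^{-2}(D^2-D)\Theta$. So (6) is a system
$$DY=F_\alpha(Y)+\alpha\xi^{-2}G_\alpha(Y),$$
with $F_\alpha,G_\alpha$ smooth in $(\alpha,Y)$ for $\Theta>0$, and $F_0(0)=G_\alpha(0)=0$. The matrix $F_0'(0)$ has characteristic polynomial $s(s-2)(s+2)^2$. Hence $\|e^{sF_0'(0)}\|\lesssim e^{2s}$ for $s\ge0$.

The residual of $Y_0$ in this system is smooth in $(\alpha,\xi^2)$ and vanishes at $\alpha=0$. At $\xi=0$ it is a bounded multiple of $2\alpha(2\alpha-1)\gamma(1-\gamma)+\alpha/2=O(\alpha^2)$. It is therefore $O(\alpha\xi^2)$ on $[\xi_\alpha,1]$. As long as $|Z|\le\xi^2/4$, we get
$$|DZ-F_0'(0)Z|\lesssim(\xi^2+\alpha\xi^{-2})|Z|+\alpha\xi^2.$$
Since $\int_{\xi_\alpha}^1(\xi^2+\alpha\xi^{-2})\,d\xi/\xi\lesssim1$, variation of constants and Gronwall's inequality give
$$\xi^{-2}|Z(\xi)|\lesssim\xi_\alpha^{-2}|Z(\xi_\alpha)|+\alpha\log(1/\alpha)=o(1).$$
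So the solution reaches $\xi=1$, stays positive, and $Y(1)\to Y_0(1)$.

*Outer region.* A homogeneous function of degree $d$ satisfies $\delta z\partial_zf=(d-t\partial_t)f$. On the line $z=1$, the operator $\partial_z^2$ therefore acts as a second-order operator in $t$ with polynomial coefficients. So (5) is a regular fourth-order ODE for $\omega(t,1)$ as long as $\omega>0$, including at $t=0$.

Its data at $t=1$ converge to those of $(1+t)^{-1}$. By continuous dependence, for small $\alpha$ the solution is smooth and positive on $0\le t\le1$. Homogeneity and evenness now define $\omega$ on all of $\Omega$.

Finally, set $\zeta_0=-\int_t^\infty\omega(s,z)\,ds\in\mathcal H^{-\alpha}$. By (5), $\mathcal E(\zeta_0)$ is independent of $t$. It lies in $\mathcal H^{2\alpha-1}$, so it tends to zero as $t\to\infty$. Hence it vanishes. ∎

*Proof of Proposition 4(b).* With $\lambda_0=(\partial_t\zeta_0)^{-1/2}$,
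$$\mathcal E'(\zeta_0)=\tfrac12\lambda_0^6\partial_t^4+\sum_{i=1}^3a_i\partial_t^i-c\,\partial_z^2,\qquad a_i\in\mathcal H^{i-2\delta}.$$
For $\zeta=t^d\varphi(zt^{-\delta})$, the equation $\mathcal E'(\zeta_0)\zeta=f$ has the form (3), with $\Psi_2=\delta^4\lambda_0(1,\eta)^6/(2c)>0$. Lemma 5 solves it near the axis, and so for large $t$ on the line $z=1$. On that line it is a linear ODE on $[0,\infty)$ with smooth coefficients and nonvanishing leading coefficient. The solution therefore extends to $t=0$. ∎

## 3. A singular solution to infinite order

Fix
$$c=8\|Q\|_2^2\big/\big\||y|Q\big\|_2^2.$$
Take $\zeta_0$ from Proposition 4, and let $\lambda_0=(\partial_t\zeta_0)^{-1/2}\in\mathcal H^\gamma$ and $L=\lambda_0(1,\cdot)$.

**Proposition 6.** *There is a function $U$ satisfying the hypotheses of Theorem 3 that is smooth on $([0,t_0]\times\mathbb R^3)\setminus\{(0,0)\}$. It satisfies $|U|\lesssim t^{-\gamma}$ and, locally uniformly as $t\to0$,*
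$$t^\gamma|U(t,t^\gamma y,t^\delta\eta)|\to L(\eta)^{-1}Q\big(y/L(\eta)\big).$$

*Proof.* Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. We use the nondegeneracy of $Q$ [17, 18] in the following form. On real radial Schwartz functions, $L_+$ is bijective, and the range of $L_-$ is the orthogonal complement of $Q$. The operator $\Gamma=1+y\cdot\nabla_y$ is skew-adjoint, and
$$L_+\Gamma Q=-2Q,\qquad L_-(|y|^2Q)=-4\Gamma Q.$$

Consider
$$U_1=\lambda^{-1}e^{i\zeta}P(t,z,x/\lambda),\qquad\lambda^{-2}=\zeta_t-\zeta_z^2, \tag{7}$$
where $\zeta$ and $\lambda$ depend on $(t,z)$. Put $\nabla_t=\partial_t-\lambda^{-1}\lambda_t\Gamma$ and $\nabla_z=\partial_z-\lambda^{-1}\lambda_z\Gamma$. Then $\mathrm{NLS}(U_1)=\lambda^{-3}e^{i\zeta}\mathcal TP$, where
$$\mathcal TP=\Delta_yP-P+|P|^2P+i\lambda^2(\nabla_t-2\zeta_z\nabla_z-\zeta_{zz})P-\lambda^2\nabla_z^2P.$$

**Step 1: the profile.** For now treat $\lambda$ and $\zeta$ as independent functions. A *monomial* is a product of an integer power of $\lambda$ and of derivatives of $\lambda$ and $\zeta$, with an even total number of $z$-derivatives. Assign the degrees $\gamma,-\alpha,-1,-\delta$ to $\lambda,\zeta,\partial_t,\partial_z$. A monomial has *order* $n$ if its degree is $n\alpha$. The operators
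$$\lambda^2\nabla_t,\qquad\lambda^2(2\zeta_z\nabla_z+\zeta_{zz}),\qquad\lambda^2\nabla_z^2$$
raise the order by $1$, $3$ and $4$ respectively.

We construct formal series $P=Q+\sum_{n\ge1}P_n$ and $\mu=\sum_{n\ge1}\mu_n$ with
$$\mathcal TP=i\mu Q. \tag{8}$$
Here $P_n$ is a finite sum of monomials of order $n$ times radial Schwartz functions of $y$, and $\mu_n$ is a real linear combination of such monomials. At order $n$, (8) reads
$$L_+\operatorname{Re}P_n+iL_-\operatorname{Im}P_n=K_n-i\mu_nQ,$$
where $K_n$ is determined by the earlier terms. This is solvable with $\mu_n=\langle\operatorname{Im}K_n,Q\rangle/\|Q\|_2^2$.

Put $b=\lambda\lambda_t$ and $\beta=-\lambda^3\lambda_{tt}$. Then $K_1=-ib\Gamma Q$, so $\mu_1=0$, and we take $P_1=\frac i4b|y|^2Q$. Next,
$$K_2=\tfrac1{16}b^2|y|^4Q^3+\tfrac14(\beta-b^2)|y|^2Q+\tfrac14b^2\Gamma(|y|^2Q).$$
So $\mu_2=0$, and we take
$$P_2=-\tfrac1{32}b^2|y|^4Q+\tfrac14\beta\rho,\qquad L_+\rho=|y|^2Q.$$
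We have $\langle Q,\rho\rangle=-\frac12\langle\Gamma Q,|y|^2Q\rangle=\frac12\||y|Q\|_2^2$. Hence
$$m:=\int|P|^2dy=\|Q\|_2^2+\tfrac14\beta\,\big\||y|Q\big\|_2^2+(\text{order}\ge3).$$

Multiply (8) by $\bar P$, integrate, and take imaginary parts:
$$\mu\operatorname{Re}\int\bar PQ=\lambda^2\Big(\tfrac12m_t-(\zeta_zm)_z-\partial_z\operatorname{Im}\int\bar P\,\nabla_zP\Big).$$
The terms of order three give
$$\mu_3=c^{-1}\lambda^2(\beta_t-c\,\zeta_{zz}). \tag{9}$$

**Step 2: the phase.** Substitute a formal series $\zeta=\sum_{k\ge0}\zeta_k$ with $\zeta_k\in\mathcal H^{(k-1)\alpha}$, and define $\lambda$ by (7). The degree of $\zeta_z^2$ exceeds that of $\zeta_t$ by $2\alpha$. So $\lambda=\sum\lambda_k$ with $\lambda_k\in\mathcal H^{\gamma+k\alpha}$. For $k\ge1$, the sum $\lambda_k+\frac12\lambda_0^3\partial_t\zeta_k$ depends only on $\zeta_0,\dots,\zeta_{k-1}$.

By (9), the component of $\mu$ of degree $3\alpha$ is $c^{-1}\lambda_0^2\mathcal E(\zeta_0)=0$. For $k\ge1$, its component of degree $(k+3)\alpha$ is
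$$c^{-1}\lambda_0^2\,\mathcal E'(\zeta_0)\zeta_k+f_k,$$
where $f_k\in\mathcal H^{(k+3)\alpha}$ depends only on $\zeta_0,\dots,\zeta_{k-1}$. By Proposition 4(b), we can choose the $\zeta_k$ successively so that $\mu=0$ as a formal series.

**Step 3: summation.** Let $\varrho=\lambda_0^{1/\gamma}\asymp t+|z|^{1/\delta}$. Let $S^d$ be the class of functions with $|\partial_t^j\partial_z^kf|\lesssim\varrho^{d-j-\delta k}$ for all $j,k$ and small $\varrho$.

By Borel summation with cutoffs in $\varrho$, choose a real $\zeta\in S^{-\alpha}$ with asymptotic expansion $\sum\zeta_k$. Define $\lambda$ by (7) for small $\varrho$, so that $\lambda=\lambda_0(1+O(\varrho^\alpha))$. Evaluated on these functions, $P_n$ belongs to $S^{n\alpha}$ with values in $\mathcal S(\mathbb R^2)$. Choose $P\sim Q+\sum P_n$ in the same way. By Steps 1 and 2, $\mathcal TP\in S^d$ for every $d$, again with values in $\mathcal S(\mathbb R^2)$.

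Each derivative of $U_1$ costs at most $\varrho^{-1-\alpha}\le\varrho^{-2}$. Thus, for all $k$ and $n$,
$$|\partial^kU_1|\lesssim\varrho^{-\gamma-2k}\langle x/\lambda\rangle^{-n},\qquad|\partial^k\mathrm{NLS}(U_1)|\lesssim\varrho^n. \tag{10}$$
In particular, $U_1$ extends smoothly by zero to the points with $t=z=0$ and $x\ne0$. Each of its derivatives grows at most like a power of $(t+|X|)^{-1}$.

Multiply $U_1$ by a spatial cutoff that equals one near $X=0$ and has small support. Call the result $U_2$, and restrict to $t\le t_0$ with $t_0$ small. By (10), $E_2=\mathrm{NLS}(U_2)$ is smooth on $[0,t_0]\times\mathbb R^3$ and vanishes to infinite order at the point $(0,0)$.

**Step 4: flatness on all of $t=0$.** Let $\mathcal I$ be the space of smooth functions of $X$ that are supported in $B_1$ and vanish to infinite order at $0$. The Taylor coefficients in $t$ of $E_2$ lie in $\mathcal I$. Multiplication by the Taylor coefficients of $U_2$ preserves $\mathcal I$.

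For $X\neq0$, solve $\mathrm{NLS}(U_2+V)=0$ as a formal series $V=\sum_{k\ge1}t^kV_k$. The recursion is
$$i(k+1)V_{k+1}=-\Box V_k-[t^k]\big(E_2+|U_2+V|^2(U_2+V)-|U_2|^2U_2\big),$$
with $V_0=0$. By induction, $V_k\in\mathcal I$ for all $k$.

Borel's lemma gives a smooth $V$, supported in $|X|\le1$, with these Taylor coefficients. It vanishes to infinite order at $(0,0)$. So for $U=U_2+V$, the function $\mathrm{NLS}(U)$ is smooth on $[0,t_0]\times\mathbb R^3$. All its derivatives vanish at $t=0$, and hence it is flat.

The remaining assertions follow from (10), $\varrho\gtrsim t$, $\lambda/\lambda_0\to1$ and $P=Q+O(\varrho^\alpha)$. ∎

## 4. Control waves and linear estimates

We turn to Theorem 3. The notation of Sections 2 and 3 is no longer in force, and no numerical exponent below is optimized.

Let $E=\mathrm{NLS}(U)$ and $q(\xi)=\xi_1^2+\xi_2^2-\xi_3^2$. Fix a smooth real $\kappa$, supported in $B_2$ and equal to one on $B_1$.

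### 4.1 The waves

Put $t_j=j^{-1/20}$, so that $t_j-t_{j+1}\asymp t_j^{21}$. For $j\ge2$ choose smooth real $\chi_j$ with
$$\operatorname{supp}\chi_j\subset[t_{j+1},t_{j-1}],\qquad|\chi_j^{(k)}|\lesssim t_j^{-21k},\qquad\sum\chi_j^2=1\ \text{ on }(0,t_2].$$

Consider the indices $\nu=(j,m)$ with $m\in\mathbb Z^3$ and $|m|\le t_j^{-9}$, and write $t_\nu=t_j$. Enumerate them by $p=p(\nu)\in\mathbb N$, with $j$ nondecreasing. Then
$$p\asymp t_\nu^{-47},\qquad\sum_\nu t_\nu^{94}<\infty,\qquad\Lambda_\nu:=p^{10}\asymp t_\nu^{-470}.$$
We work on $(0,T]$ with $T=t_J$ and $J$ large, and keep only the indices with $j\ge J$. **All implicit constants are independent of $J$.**

With $\Lambda=\Lambda_\nu$ and $r=-q(m)/16$, define
$$\xi_\nu^\pm=\frac m2\pm\Big(\big(\Lambda+\tfrac r\Lambda\big)\cos\tfrac1p,\ \big(\Lambda+\tfrac r\Lambda\big)\sin\tfrac1p,\ \Lambda-\tfrac r\Lambda\Big).$$
These frequencies satisfy the resonance relations
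$$\xi_\nu^++\xi_\nu^-=m,\qquad q(\xi_\nu^+)+q(\xi_\nu^-)=0. \tag{11}$$
Their group velocities are
$$b_\nu^\pm=\nabla q(\xi_\nu^\pm)=\pm2\Lambda\big(\cos\tfrac1p,\sin\tfrac1p,-1\big)+O(t_\nu^{-9}). \tag{12}$$

Set $N_0=10^4$. A *control* is an element of
$$\mathcal K=\{(c_\nu):c_\nu\in\mathbb C,\ |c_\nu|\le t_\nu^{2N_0}\}.$$
This set is convex, and compact in the product topology. Given $c\in\mathcal K$, put $a_\nu^+=|c_\nu/2|^{1/2}$ and $a_\nu^-=c_\nu/(2a_\nu^+)$, with both equal to zero if $c_\nu=0$. These amplitudes depend continuously on $c_\nu$, and
$$2a_\nu^+a_\nu^-=c_\nu,\qquad|a_\nu^+|^2+|a_\nu^-|^2=|c_\nu|. \tag{13}$$

For each $(\nu,\pm)$ we now build a wave $W=W_\nu^\pm$. We drop these indices from $a,b,\xi$.

Let $\ell(X)=x_1-z$. This is a null coordinate, so $\Box f(\ell(X))=0$ for every $f$. By (12), $|b|\le3\Lambda\le|\ell(b)|$. Put
$$s(X)=\ell(X)/\ell(b),\qquad X^\perp=X-s(X)b,\qquad\psi(X)=\chi_j(-s(X))\,\kappa(X^\perp/8).$$
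Then $|X^\perp|\le3|X|$, and each derivative of $\psi$ is bounded uniformly in $\nu$.

Let $\sum t^kY_k$ be the formal power series solution of (1) with $Y_0=a\psi$. Each $Y_k$ is supported in $\operatorname{supp}\psi$, and $\|Y_k\|_{C^n}\lesssim_{k,n}|a|$. Let $Y$ be a Borel sum of this series, formed with time cutoffs independent of $\nu$ and $a$ on the terms $k\ge1$. Then $Y$ depends continuously on $a$, and
$$|\partial^kY|\lesssim|a|,\qquad|\partial^k\mathrm{NLS}(Y)|\lesssim|a|t^n\qquad\text{for all }k,n.$$
Where $|X^\perp|<8$, the series is that of the null-direction solution $a\psi e^{it|a\psi|^2}$ used in [1]. So $Y=a\psi+O(|a|^3)$ there.

Define $W$ by a Galilean transformation:
$$W(t,X)=e^{i(\xi\cdot X-q(\xi)t)}\,Y(t,X-bt).$$

**Lemma 7.** *For large $J$ and $0\le t\le T$, the following hold.*

1. *For all $k,n$,*
$$\|W\|_{H^k}+t^{-n}\|\mathrm{NLS}(W)\|_{H^k}\lesssim|a|\Lambda^{k+1/2}.$$
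*The same holds for time derivatives and Schwartz seminorms, with other powers of $\Lambda$.*
2. *$W$ vanishes on $B_2$ unless $t_{j+2}<t<t_{j-2}$. On $B_2$,*
$$W=a\chi_j(t)e^{i(\xi\cdot X-q(\xi)t)}+O(|a|t_j^{449}).$$
3. *If $t\le t_{j+2}$, the support of $W(t)$ is disjoint from that of every other wave.*

*Proof.* On the support of $W(t)$ we have $|X^\perp|\le16$ and $t-s(X)\in[t_{j+1},t_{j-1}]$. This set has volume $O(\Lambda)$ and lies in a ball $B_{C\Lambda}$. Galilean invariance then gives part 1.

On $B_2$ we have $|X^\perp|\le6$ and $|s(X)|\lesssim\Lambda^{-1}\asymp t_j^{470}$. This gives part 2.

For part 3, let $t\le t_{j+2}$. On the support, $s(X)<0$ and $|s(X)b|\gtrsim\Lambda t_j^{21}\gtrsim p^9$. The two waves with the same $\nu$ are separated by the sign of $\ell(X)$. A wave with index $\nu'\ne\nu$ stays within distance $16$ of its line $\mathbb Rb'$. By (12), this line makes an angle $\gtrsim\min(p,p')^{-2}\ge p^{-2}$ with $\mathbb Rb$. So the support of $W(t)$ is at distance $\gtrsim p^7$ from it. ∎

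### 4.2 Function spaces

Put $|f|_{\sigma,t}=\|\langle t^3\nabla\rangle^\sigma f\|_{L^2}$. For integers $\sigma\le2$ and real $n\ge6$, define spaces of continuous functions on $(0,T]$ by the norms
$$\|f\|_{\mathcal Y^{\sigma,n}}=\sup_t t^{-n}|f(t)|_{\sigma,t},$$
$$\|v\|_{\mathcal X^{\sigma,n}}=\sup_t t^{-n}\big(|v(t)|_{\sigma,t}+t^6|\partial_tv(t)|_{\sigma-2,t}\big).$$
We use three elementary facts, all uniform in $t$.

- If $|\nabla^kA|\lesssim t^{-e-3k}$ for $k\le|\sigma|$, then $|Af|_{\sigma,t}\lesssim t^{-e}|f|_{\sigma,t}$.
- If $f$ is supported in $B_1$, then $|f|_{\sigma,t}^2\asymp\sum_{m\in\mathbb Z^3}\langle t^3m\rangle^{2\sigma}|\hat f(m)|^2$. Here $\hat f(m)$ are the Fourier coefficients on $[-\pi,\pi]^3$.
- If $f$ is periodic, the same sum bounds $|\kappa f|^2_{\sigma,t}$ up to a constant.

For $\sigma\ge0$ these follow from the Leibniz rule and Parseval's identity. For $\sigma<0$ they follow by duality.

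The linearized potential splits as
$$2|U|^2v+U^2\bar v=\bar U\,\mathcal Bv+\mathcal Rv,$$
where
$$\mathcal Bv=2Uv+\frac{U^3}{1+|U|^2}\bar v,\qquad\mathcal Rv=\frac{U^2}{1+|U|^2}\bar v.$$
By (2), the real-linear operators $\mathcal R$, $\mathcal B$ and $\partial_t\mathcal B$ have norms $O(1)$, $O(t^{-1})$ and $O(t^{-3})$ with respect to every $|\cdot|_{\sigma,t}$.

Define
$$\Pi f(t,X)=\sum_{\nu=(j,m)}\chi_j(t)^2\hat f(t_j,m)e^{im\cdot X},\qquad\mathcal M=\bar U(1-\Pi)\mathcal B+\mathcal R.$$
The waves will cancel $\bar U\Pi\mathcal B$ and leave $\mathcal M$. Finally, let
$$Gf(t)=-i\int_0^te^{i(t-s)\Box}f(s)\,ds,$$
so that $(i\partial_t+\Box)Gf=f$.

**Lemma 8.** *The following maps are bounded.*

1. *$G:\mathcal Y^{\sigma,n}\to\mathcal X^{\sigma,n+1}$.*
2. *$G:\mathcal Y^{\sigma,n}\cap\mathcal Y^{\sigma-1,n'}\to\mathcal X^{\sigma,(n+n')/2}$, on functions supported in $B_1$.*
3. *$\mathcal M:\mathcal X^{\sigma,n}\to\mathcal Y^{\sigma,n-2}$ and $G\mathcal M:\mathcal X^{\sigma,n}\to\mathcal X^{\sigma,n+1}$, for $n\ge8$.*

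*Proof.* For $s\le t$ we have $|f|_{\sigma,t}\le(t/s)^6|f|_{\sigma,s}$. Together with $\partial_tGf=i\Box Gf-if$, this gives part 1.

For part 2 we use the local smoothing estimate
$$\|\kappa e^{is\Box}g\|_{L^2([0,1]\times\mathbb R^3)}\lesssim\|\langle\nabla\rangle^{-1/2}g\|_2.$$
It follows from the one-dimensional estimate [19], applied in the coordinate in which the frequency is largest. Uniformly in $0<h\le1$, the commutator $[\langle h\nabla\rangle^r,\kappa]$ satisfies $\|[\langle h\nabla\rangle^r,\kappa]g\|_2\lesssim\|\langle h\nabla\rangle^{r-1}g\|_2$. Hence
$$\|\langle h\nabla\rangle^r\kappa e^{is\Box}g\|_{L^2L^2}\lesssim\|\langle h\nabla\rangle^{r-1/2}g\|_2.$$
By duality, for $f$ supported in $B_1$ and any real $\sigma$,
$$\|\langle h\nabla\rangle^\sigma Gf(t)\|_2^2\lesssim\int_0^t\|\langle h\nabla\rangle^{\sigma-1/2}f(s)\|_2^2\,ds. \tag{14}$$
Take $h=t^3$ and use $|f|_{\sigma-1/2,t}^2\le|f|_{\sigma,t}|f|_{\sigma-1,t}$. The time derivative is again estimated from the equation.

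For part 3, let $\|v\|_{\mathcal X^{\sigma,n}}\le1$. Then $\mathcal Rv\in\mathcal Y^{\sigma,n}$, which is covered by part 1. Let $S_j$ be the partial Fourier sum over $|m|\le t_j^{-9}$. The rest of $\mathcal Mv$ is
$$\bar U\sum_j\chi_j^2(1-S_j)(\mathcal Bv)(t)+\bar U\sum_j\chi_j^2S_j\big((\mathcal Bv)(t)-(\mathcal Bv)(t_j)\big).$$
In the first sum $\langle t^3m\rangle\gtrsim t^{-6}$. So the first term lies in $\mathcal Y^{\sigma,n-2}\cap\mathcal Y^{\sigma-1,n+4}$, and part 2 applies.

In the second sum $\langle t^3m\rangle\lesssim t^{-6}$, $|t-t_j|\lesssim t^{21}$ and $|\partial_t(\mathcal Bv)|_{\sigma-2,t}\lesssim t^{n-7}$. So the second term has $|\cdot|_{\sigma,t}$ norm
$$\lesssim t^{-1}\,t^{-12}\,t^{21}\,t^{n-7}=t^{n+1},$$
and part 1 applies. ∎

## 5. Proof of Theorem 3

### 5.1 The equations

Given $c\in\mathcal K$, let $w$ be the sum of all the waves $W_\nu^\pm$. Put
$$g=\sum_\nu c_\nu\chi_j^2e^{im\cdot X},\qquad\theta(t)=2\int_0^t\sum_\nu|c_\nu|\chi_j(s)^2\,ds.$$
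We look for a solution of the form
$$u=U+w+y,\qquad y=i\theta U+v.$$
Define
$$H=2U|w|^2+\bar Uw^2-\theta'U-\bar Ug,\qquad\mathcal Fv=\sum_W\big(2|W|^2v+W^2\bar v\big),$$
where the last sum is over all waves. The linearization of (1) at $U$ sends $i\theta U$ to $-\theta'U+i\theta E$. Expanding the cubic term therefore gives
$$\mathrm{NLS}(u)=(i\partial_t+\Box)v+\mathcal M(v+w)+\mathcal Fv+H+F(v)+\bar U\big(g+\Pi\mathcal B(v+w)\big), \tag{15}$$
where
$$\begin{aligned}F(v)={}&(1+i\theta)E+\mathrm{NLS}(w)+\big[2|w|^2y+w^2\bar y-\mathcal Fv\big]+|y|^2y\\&+\big[4U\operatorname{Re}(w\bar y)+2\bar Uwy\big]+\big[2(U+w)|y|^2+(\bar U+\bar w)y^2\big].\end{aligned}$$

We first solve, for each $c\in\mathcal K$,
$$v=\Phi_c(v):=-G\big[\mathcal Mw+H+(\mathcal M+\mathcal F)v+F(v)\big]. \tag{16}$$
We then define a new sequence
$$c_\nu'=-\widehat{\mathcal B(v+w)}(t_j,m). \tag{17}$$
If $c'=c$, the last term of (15) vanishes and $u$ solves (1).

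Say that $c\in\mathcal K$ has *order* $N$ if $|c_\nu|\le At_\nu^{2N}$ for some $A$, where $N\ge N_0$ is an integer. Every control has order $N_0$ with $A=1$. Below, constants depend only on $N$, $A$ and $U$, and membership in a space includes such a bound on the norm. We will show that $|c'_\nu|\lesssim t_\nu^{2N+2}$.

### 5.2 Estimates for the waves

Let $c$ have order $N$, and put $d=1300$. By Lemma 7(1),
$$\|w\|_{H^2}\lesssim1,\qquad\sum_{t_\nu\le2t}\|W_\nu^\pm\|_{H^2}\lesssim\sum_{t_\nu\le2t}t_\nu^{N-1175}\lesssim t^{N-d}.$$
By Lemma 7(2) and (3), a wave with $t_\nu>2t$ meets neither $B_2$ nor any other wave at time $t$. Since $H^2$ is an algebra,
$$\begin{gathered}\|\kappa w\|_{H^2}\lesssim t^{N-d},\qquad\|\mathrm{NLS}(w)\|_{H^2}\lesssim t^{3N-3d},\\ \Big\||w|^2-\sum|W|^2\Big\|_{H^2}+\Big\|w^2-\sum W^2\Big\|_{H^2}\lesssim t^{2N-2d}.\end{gathered} \tag{18}$$

The coefficients of $\mathcal F$ have $C^k$ norm $\lesssim\sum t_\nu^{2N-470k}$. So Lemma 8 gives a bounded map
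$$K:=-G(\mathcal M+\mathcal F):\mathcal X^{\sigma,n}\to\mathcal X^{\sigma,n+1}\qquad\text{if }470|\sigma|\le2N-94. \tag{19}$$

At time $t$, only $O(t^{-27})$ waves meet $B_2$, and they all have $t_\nu\asymp t$. For each of them, $\kappa W$ is $e^{i\xi\cdot X}$ times a function supported in $B_2$ whose spatial derivatives are all $O(t^N)$. Moreover $\langle t^3\xi\rangle\asymp t^{-467}$, and a time derivative costs at most $\Lambda^2$. Hence, for every $\sigma\le2$,
$$\kappa w\in\mathcal X^{\sigma,N-27-467\sigma},\qquad\|\kappa w\|_\infty\lesssim t^{N-27},\qquad|\theta|+|\theta'|\lesssim t^{2N-27}. \tag{20}$$
Note that $\mathcal Mw=\mathcal M(\kappa w)$ and $\mathcal Bw=\mathcal B(\kappa w)$.

Next we claim that
$$H\in\mathcal Y^{2,2N-2d-5}\cap\mathcal Y^{-1,2N+300}. \tag{21}$$
The first bound follows from (2), (18), (20) and $\|g\|_{C^2}\lesssim t^{2N-45}$.

For the second, replace each wave by the plane wave in Lemma 7(2). The error in $L^2$ is $O(t^{2N-55+449})$. By (11) and (13), the terms $2U|W|^2$ then sum to $\theta'U$, and the terms $2\bar UW_\nu^+W_\nu^-$ sum to $\bar Ug$.

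Every remaining product has spatial frequency $\gtrsim p^9\asymp t^{-423}$. Indeed, its third component is $\pm\Lambda_\nu\pm\Lambda_{\nu'}+O(t^{-9})$, and the first two terms do not cancel. There are $O(t^{-54})$ such products. Their total contribution to $|H|_{-1,t}$ is $O(t^{2N-55+420})$. This proves (21).

### 5.3 Solving for $v$

Let $N_0-d\le n\le N-d$. For $v$ in a bounded subset of $\mathcal X^{2,n}$, we have $\|y\|_{H^2}\lesssim t^{n-6}$. Also $\|U\|_{H^2}\lesssim t^{-5}$. By (18) and (20), each term of $F(v)$ is of one of three kinds:

- it is independent of $v$ and $O(t^{2N-40})$ in $H^2$;
- it is linear in $v$, with a coefficient that is $O(t^{N-d-5})$ in $H^2$;
- it is at least quadratic in $v$, with a coefficient that is constant or $O(t^{-5})$ in $H^2$.

So $F:\mathcal X^{2,n}\to\mathcal Y^{2,n}$ is bounded and Lipschitz on bounded sets. By Lemma 8 and (19)–(21), so is
$$\Phi_c:\mathcal X^{2,n}\to\mathcal X^{2,n+1}. \tag{22}$$

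The inclusion $\mathcal X^{2,n+1}\subset\mathcal X^{2,n}$ has norm at most $T$. Take $N=N_0$ and $A=1$. For small $T$, the map $\Phi_c$ is then a contraction of the unit ball of $\mathcal X^{2,N_0-d}$, uniformly in $c\in\mathcal K$. Let $v=v_c$ be its fixed point. If $c$ has order $N$, repeated use of (22) gives
$$v\in\mathcal X^{2,N-d}, \tag{23}$$
with no further restriction on $T$.

The fixed point depends continuously on $c$. To see this, let $c^{(i)}\to c$ coordinatewise in $\mathcal K$. Then $w^{(i)}\to w$ in $C([0,T];H^2)$ by dominated convergence. For fixed $v$, the bracket in (16) is bounded in $\mathcal Y^{2,N_0-d-2}$ and converges in $H^2$, locally uniformly on $(0,T]$.

So $\Phi_{c^{(i)}}(v)\to\Phi_c(v)$ in $CH^2\cap C^1L^2$ locally on $(0,T]$. This sequence is bounded in $\mathcal X^{2,N_0-d+1}$, so it converges in $\mathcal X^{2,N_0-d}$. Since the contractions are uniform, $v_{c^{(i)}}\to v_c$. In particular, each $c_\nu'$ is a continuous function of $c$.

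### 5.4 The new control is smaller

**Lemma 9.** *If $c$ has order $N$, then $|c'_\nu|\lesssim t_\nu^{2N+2}$.*

*Proof.* Iterating (16) gives $v=v_1+v_2+v_3$, where
$$v_1=-\sum_{k<2N}K^kG\mathcal Mw,\qquad v_2=-\sum_{k<2N}K^kG\big(H+F(v)\big),\qquad v_3=K^{2N}v.$$
By (19) and (23), $v_3\in\mathcal X^{2,3N-d}$.

*An $L^2$ bound.* By (20) and Lemma 8(3), $\mathcal Mw\in\mathcal Y^{0,N-29}\cap\mathcal Y^{-1,N+438}$. It is supported in $B_1$, so Lemma 8(2) and (19) give $v_1\in\mathcal X^{0,N+200}$. By (18), (21) and (23), we have $H+F(v)\in\mathcal Y^{2,2N-2d-20}$. Hence $v_2\in\mathcal X^{0,N+200}$ as well, and
$$\|y(t)\|_2\lesssim t^{N+200}. \tag{24}$$

*The term $v_2$.* We estimate $F(v)$ again, now using (24).

- The first line of $F(v)$ is $O(t^{3N-3d-20})$ in $H^2$, by (18), (20) and (23).
- The first bracket on the second line is $O(t^{-1}t^{N-27}t^{N+200})$ in $L^2$.
- The last bracket is $O(t^{-1}t^{2N+400})$ in $L^1$, and $|f|_{-2,t}\lesssim t^{-9/2}\|f\|_1$.

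With (21), this gives $H+F(v)\in\mathcal Y^{-2,2N+100}$. Therefore
$$v_2+v_3\in\mathcal X^{-2,2N+100}.$$

*The terms $w$ and $v_1$.* Take $M=\lceil N/400\rceil$. Then $470M\le2N-94$, so (19) applies with $\sigma=-M$. With (20) and Lemma 8(3), we get
$$\kappa w+v_1\in\mathcal X^{-M,N-27+467M}.$$

The frequencies in (17) satisfy $\langle t_\nu^3m\rangle\lesssim t_\nu^{-6}$. Hence
$$|c'_\nu|\lesssim t_\nu^{-1}\big(t_\nu^{-12}\,t_\nu^{2N+100}+t_\nu^{-6M}\,t_\nu^{N-27+467M}\big)\lesssim t_\nu^{2N+2},$$
because $461M\ge N+30$. ∎

Apply Lemma 9 with $N=N_0$ and $A=1$. For small $T$, which we now fix, $c\mapsto c'$ maps $\mathcal K$ continuously into itself. By the Schauder–Tychonoff theorem it has a fixed point $c$. By (15), the corresponding $u\in C((0,T];H^2)$ solves (1).

Since $c=c'$, Lemma 9 and induction show that **$c$ has every order**.

### 5.5 Regularity

The amplitudes $a_\nu^\pm$ now decay faster than any power of $\Lambda_\nu$. By Lemma 7, $w\in C^\infty([0,T];\mathcal S)$ and $w$ is flat on $B_2$. Also $\mathrm{NLS}(w)$ and its time derivatives are $O(t^\infty)$ in $\mathcal S$. By (20) and (23), $y=O(t^\infty)$ in $H^2$.

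Write $\mathcal C(u)=|u|^2u$. Then
$$y=-G\big[E+\mathrm{NLS}(w)+f\big]-G\big[\mathcal C(w+y)-\mathcal C(w)\big], \tag{25}$$
where $f=\mathcal C(U+w+y)-\mathcal C(U)-\mathcal C(w+y)$ is supported in $B_1$.

Suppose $y=O(t^\infty)$ in $H^s$ for some $s\ge2$. Then the same holds for $f$. By (14) with $h=1$, the first term of (25) is $O(t^\infty)$ in $H^{s+1/2}$. The second term does not involve $U$. Since $y$ is bounded and $w$ is smooth,
$$\|\mathcal C(w+y)-\mathcal C(w)\|_{H^{s+1/2}}\lesssim\|y\|_{H^{s+1/2}}.$$
Local existence for (25) in $H^{s+1/2}$ (with the first term regarded as given), uniqueness in $H^2$, and Gronwall's inequality give $y=O(t^\infty)$ in $H^{s+1/2}$ on $[0,T]$. By induction this holds in every $H^s$.

Consequently
$$(i\partial_t+\Box)y=A_1y+A_2\bar y+f_0,$$
where $A_1,A_2$ are bounded with all their spatial derivatives, and $f_0=O(t^\infty)$ in $\mathcal S$. The commutator $[\Box,\langle X\rangle^k]$ costs one derivative and $k-1$ powers of $\langle X\rangle$. Energy estimates with truncated weights and induction on $k$ give $\langle X\rangle^ky=O(t^\infty)$ in every $H^s$. The equation then gives the same bounds for the time derivatives.

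Thus $u-U=w+y$ belongs to $C^\infty([0,T];\mathcal S)$ and is flat on $B_1$. This proves Theorem 3. ∎

## 6. Proof of Theorem 1

Apply Theorem 3 to the function $U$ of Proposition 6, and replace $u(t)$ by $\bar u(T-t)$. The correction to $U$ is smooth and bounded up to the singular time. So assertions 2 and 3 and the $L^\infty$ rate follow from Proposition 6.

Integrating assertion 3 over $|y|,|\eta|\le1$ gives
$$\|u(t)\|_{L^3}^3\gtrsim\tau^{-3\gamma}\,\tau^{2\gamma+\delta}=\tau^{-2\alpha}.$$
Since $H^{1/2}(\mathbb R^3)\subset L^3(\mathbb R^3)$, every $H^s$ norm with $s\ge\frac12$ blows up. ∎
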